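\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\X}{\mathbf{X}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tv}{\mathrm{d}_{\mathrm{TV}}}
\newcommand{\kl}{\mathrm{d}_{\mathrm{KL}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cpt}{P_{\mathrm{CPT}}}
\newcommand{\Cross}{\mathrm{Cross}}
\newcommand{\Draw}{\mathrm{Draw}}
\DeclareMathOperator{\per}{per}

\title{The conditional permutation test in polylogarithmic parallel time, for every model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conditional permutation test of Berrett, Wang, Barber and Samworth requires random permutations weighted by their likelihood under a model for $X|Z$. We show that these permutations can be drawn in $O(\log^2 n)$ parallel time, on polynomially many processors, for \emph{every} model and every set of confounder values. No smoothness, overlap, positivity or dimension condition is needed. For any test statistic, the resulting test has the Type~I error control of the ideal test, and under the model it has the same power against every alternative, both up to an arbitrary inverse polynomial error. In contrast, samplers built from swaps or short cycles can have no power at all. The proof has two parts. A likelihood ratio identity shows that data generated by a model avoid the instances on which sampling from a permanent requires learning weights. An entropy inequality shows that recombining two partial permutations, whose target distributions may be nearly singular to each other, reduces their combined Kullback--Leibler error by a constant factor.
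\end{abstract}

\section{Introduction}\label{sec:intro}

A permutation test of independence works with any statistic, and its resampling step costs almost nothing. Neither advantage is automatic once we control for a confounder $Z$. Some assumption is needed for the testing problem to be solvable at all \cite{SP}, and a common choice is to assume that the distribution of $X|Z$ is known or well estimated \cite{CFJL}. Under this assumption, the conditional permutation test (CPT) of Berrett, Wang, Barber and Samworth \cite{BWBS} recovers the first advantage. It is valid in finite samples for any statistic, and it is unaffected by errors in the base measure of the model.

The price is computational. The CPT draws permutations from a distribution whose normalizing constant is a matrix permanent. Berrett et al.\ sample from it with a Markov chain that performs many swaps in each parallel round. They find that a few dozen rounds suffice in their simulations, and they leave open both the efficiency of the chain and the question of whether better proposals would help. An inefficient sampler does not make the test invalid, but it can remove its power.

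One would like a sampler that needs few rounds whatever the model may be. At first sight this is too much to ask. Up to scaling, every nonnegative matrix with positive permanent is the likelihood matrix of some data set under some model, and no fast parallel sampler is known for general permanents. We show that the goal can nevertheless be reached. The reason is statistical: the model that defines the matrix is also the model that generated the data.

\subsection{Summary of contributions}

We introduce the \emph{crossover sampler}. It produces a conditional permutation in $O(\log n)$ rounds, each taking $O(\log n)$ parallel time, with expected total variation error at most $n^{-c}$ for any chosen $c$. The constants depend only on $c$ (Theorem~\ref{thm:main}). Under the model, the resulting p-value equals the ideal CPT p-value with high probability, for every statistic and every dependence of $Y$ on $(X,Z)$. When the model is wrong, it is with high probability no smaller than the ideal p-value (Theorem~\ref{thm:test}). To our knowledge, no sampler for the CPT with polylogarithmic parallel time was known in this generality.

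The analysis rests on a model-free bound on the weight of incomplete permutations (Theorem~\ref{thm:ratio}) and on an entropy contraction for the crossover move (Theorem~\ref{thm:contraction}).

These are complexity results. The number of processors is a polynomial of large degree, and we do not propose running the sampler with the constants given here. We also do not obtain a fast parallel sampler for the permanent of an arbitrary matrix.

\section{Background}\label{sec:background}

Write $\X=(X_1,\dots,X_n)$, with $n\ge2$, and similarly $\Y$ and $\Z$. A model is a conditional distribution $Q(\cdot|z)$ with density $q(\cdot|z)$ relative to a $\sigma$-finite measure $\nu$. We say that \emph{the model holds} if, given $\Z$, the $X_i$ are independent with $X_i\sim Q(\cdot|Z_i)$. This places no restriction on $\Z$, which may be a fixed design, or on the distribution of $\Y$ given $(\X,\Z)$. In particular it covers both the null hypothesis and all alternatives.

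Parallel time refers to a concurrent-read, exclusive-write parallel random access machine. Real arithmetic, uniform random draws and density evaluations have unit cost.

\subsection{The conditional permutation test}

Given the data, the CPT draws $\pi^{(1)},\dots,\pi^{(M)}$ independently from
\begin{equation}\label{eq:cpt}
\cpt(\pi)\ \propto\ \prod_{i=1}^n q(X_{\pi(i)}|Z_i).
\end{equation}
With $\X_\pi=(X_{\pi(1)},\dots,X_{\pi(n)})$ and a statistic $T$, it reports
\begin{equation}\label{eq:pval}
p=\frac{1+\#\{m: T(\X_{\pi^{(m)}},\Y,\Z)\ge T(\X,\Y,\Z)\}}{1+M}.
\end{equation}
We call this the ideal test. A data set is \emph{admissible} if some permutation has positive weight in \eqref{eq:cpt}, which is almost surely the case under the model. Otherwise we set $p=1$.

Suppose that the triples $(X_i,Y_i,Z_i)$ are i.i.d., that $X$ and $Y$ are conditionally independent given $Z$, and that the true distribution of $X|Z$ is $Q_\star$. Theorem~4 of \cite{BWBS} states that, for all $\alpha\in[0,1]$,
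\begin{equation}\label{eq:bwbs}
\PP\{p\le\alpha\mid\Y,\Z\}\le\alpha+\tv\big(Q_\star^n(\cdot|\Z),Q^n(\cdot|\Z)\big),
\end{equation}
where $Q^n(\cdot|\Z)$ is the product of the distributions $Q(\cdot|Z_i)$.

\subsection{Samplers based on local moves}

The sampler of \cite{BWBS} starts from the observed data and repeatedly offers swaps to disjoint pairs of observations. Arranged as in \cite{BC}, it yields a valid p-value after any number of rounds. The following elementary example shows why no choice of swap proposals can give a guarantee of power for all models.

\begin{example}\label{ex:girth}
Take an $8$-regular bipartite graph with $n$ vertices on each side and no cycle of length at most $2\ell$. For infinitely many $n$ such graphs exist with $\ell$ of order $\log n$: take bipartite double covers of the graphs of \cite{ES}. Let $Z_i$ be the $i$th left vertex, and let $Q(\cdot|z)$ be uniform on the neighbours of $z$.

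Suppose that $\X_\pi$ has positive likelihood and differs from $\X$ exactly on a nonempty set $I$. The edges $\{Z_i,X_i\}$ and $\{Z_i,X_{\pi(i)}\}$, for $i\in I$, form a graph with all degrees even. It contains a cycle, so $|I|>\ell$. Hence a sampler that moves between vectors of positive likelihood, changing at most $\ell$ entries per elementary move, never leaves $\X$. Its p-value is always $1$.

Now let $\Y=\X$ and $T=\#\{i:X_i=Y_i\}$. The vector $\X$ is uniform on $8^n$ values, which give rise to at most $\binom{2n-1}{n}\le4^n$ multisets. An ideal copy therefore equals $\X$ with probability at most $2^{-n}$. So the ideal p-value is $1/(M+1)$ with probability at least $1-M2^{-n}$.
\end{example}

\subsection{Other algorithms for weighted matchings}

The distribution \eqref{eq:cpt} is a weighted distribution on the perfect matchings of a bipartite graph. Jerrum and Sinclair \cite{JS} gave a polynomial-time sampler when near-perfect matchings outnumber perfect ones by at most a polynomial factor. They verified this condition for dense graphs and for most graphs in a random graph model. Jerrum, Sinclair and Vigoda \cite{JSV} removed the condition by learning correcting weights along an annealing schedule. Chen, Guo, Vigoda and Yang \cite{CGVY} recently reduced the total cost of this approach to $n^3$, up to logarithmic factors. Their weights are learned over $O(n\log^2n)$ successive stages.

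Less is known in parallel. A perfect matching can be found in polylogarithmic time \cite{MVV}, but Teng \cite{Teng} identified an obstruction to simulating the standard Markov chains that quickly. Perfect matchings of planar graphs can be sampled in time about $n^{1/3}$ \cite{AGR}. For matchings that need not be perfect, at a fixed activity, the time is polylogarithmic on graphs of polylogarithmic degree \cite{HKLYZ} and at most about $\sqrt n$ on general graphs \cite{MY}. We will need unbounded degrees, arbitrary weights, and an activity that grows polynomially with $n$.

The same distribution is also the posterior in broken sample and planted matching problems \cite{DFG}. Local approximations to such posteriors are studied in \cite{FWY}.

\section{Partial permutations under the model}\label{sec:ratio}

Since \eqref{eq:cpt} does not involve normalizing constants, we allow the model to be supplied as
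\[
\tilde q(x|z)=q(x|z)h(x)c(z)
\]
for unknown positive functions $h$ and $c$, together with a bound $\Gamma\ge\max_{i,k}c(Z_i)/c(Z_k)$. If the density itself is available, then $\Gamma=1$. We scale the likelihood matrix so that its columns sum to one:
\begin{equation}\label{eq:A}
A_{ij}=\frac{\tilde q(X_j|Z_i)}{\sum_{k=1}^n\tilde q(X_j|Z_k)} .
\end{equation}
These are the weights of the balance heuristic in multiple importance sampling \cite{VG}. The scaling leaves \eqref{eq:cpt} unchanged, but it matters for incomplete permutations.

A \emph{matching} $\sigma$ is a set of pairs $(i,j)$ with $A_{ij}>0$, no two of which share a row or a column. We regard rows and columns as vertices, and these pairs as edges. Let
\[
A(\sigma)=\prod_{(i,j)\in\sigma}A_{ij},\qquad m_k=\sum_{|\sigma|=k}A(\sigma),\qquad
\mu_\lambda(\sigma)=\frac{\lambda^{|\sigma|}A(\sigma)}{\sum_k\lambda^km_k}.
\]
This is the monomer--dimer distribution \cite{HL} with activity $\lambda>0$. Matchings of size $n$ are permutations, and $\mu_\lambda$ conditioned on $|\sigma|=n$ is $\cpt$.

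For a general matrix with unit column sums, $m_{n-1}/m_n$ may be exponentially large. A draw from $\mu_\lambda$ is then unlikely to be a permutation unless $\lambda$ is exponentially large too. Our first result shows that this is improbable under any model.

\begin{theorem}\label{thm:ratio}
Suppose that the model holds. Then, for $1\le r\le n$,
\begin{equation}\label{eq:ratio}
\E\left[\frac{m_{n-r}}{m_n}\,\middle|\,\Z\right]\le\binom nr\frac{(\Gamma n)^r}{r!}.
\end{equation}
Consequently, for every $\lambda>0$,
\[
\E\big[\mu_\lambda(|\sigma|<n)\mid\Z\big]\le\frac{2\Gamma n^2}{\lambda}.
\]
\end{theorem}

\begin{proof}
Fix $\Z$. Put $q_i=q(\cdot|Z_i)$, $c_i=c(Z_i)$ and $s=\sum_iq_i$. Let $H(\x)$ be the matrix with entries $q_i(x_j)$, and let $H^{I,J}(\x)$ be this matrix with the rows in $I$ and the columns in $J$ deleted. The empty matrix has permanent $1$. By \eqref{eq:A},
\[
\frac{m_{n-r}}{m_n}
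=\sum_{|I|=|J|=r}\frac{\per H^{I,J}(\X)}{\per H(\X)}\cdot
\frac{\prod_{j\in J}\sum_kc_kq_k(X_j)}{\prod_{i\in I}c_i}
\le\Gamma^r\,\frac{N(\X)}{\per H(\X)},
\]
where
\[
N(\x)=\sum_{|I|=|J|=r}\per H^{I,J}(\x)\prod_{j\in J}s(x_j).
\]
The ratio $N/\per H$ is symmetric in the coordinates of $\x$. We may therefore compute its mean after shuffling $\X$ uniformly. The shuffled vector has density $\per H(\x)/n!$, so
\[
\E\left[\frac{N(\X)}{\per H(\X)}\,\middle|\,\Z\right]
=\frac1{n!}\int_{\{\per H>0\}}N\,\mathrm d\nu^n
\le\frac1{n!}\binom nr^2(n-r)!\,n^r=\binom nr\frac{n^r}{r!}.
\]
Here we used $\int q_i\,\mathrm d\nu=1$ and $\int s\,\mathrm d\nu=n$. This proves \eqref{eq:ratio}.

The second claim is trivial if $\Gamma n^2>\lambda$. Otherwise, since $\mu_\lambda(|\sigma|<n)\le\sum_{r\ge1}\lambda^{-r}m_{n-r}/m_n$, its mean is at most $\sum_{r\ge1}(\Gamma n^2/\lambda)^r/(r!)^2\le2\Gamma n^2/\lambda$.
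\end{proof}

The case $r=1$, $\Gamma=1$ has a direct interpretation. The ratio $m_{n-1}/m_n$ is a sum of $n^2$ likelihood ratios for the unordered sample. The term $(i,k)$ compares the model with the one in which $X_i$ is drawn from $Q(\cdot|Z_k)$. If the densities are positive, the mean is exactly $n^2$, however strong the confounding is.

\section{The crossover sampler}\label{sec:sampler}

By Theorem~\ref{thm:ratio}, it suffices to sample from $\mu_\lambda$ for a polynomially large $\lambda$. Sampling at $\lambda=1/n$ is easy. Ordinary annealing would connect the two through polynomially many intermediate activities, since $\mu_\lambda$ and $\mu_{\kappa\lambda}$ can be nearly singular for any fixed $\kappa>1$. We describe a move that bridges a fixed ratio
\[
\kappa=1+\tfrac1{400},
\]
so that logarithmically many activities suffice.

\subsection{Recombining two matchings}

The edges that belong to exactly one of two matchings $\sigma,\tau$ form disjoint paths and cycles. Along each of these, the edges alternate between $\sigma$ and $\tau$.

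\begin{algorithm}[ht]
\caption{The crossover $\Cross(\sigma,\tau)$}\label{alg:cross}
\begin{algorithmic}
\STATE Keep all edges of $\sigma\cap\tau$.
\STATE Independently for each path or cycle $C$ of $\sigma\triangle\tau$, keep $\sigma\cap C$ with probability
\[
\frac{\kappa^{|\sigma\cap C|}}{\kappa^{|\sigma\cap C|}+\kappa^{|\tau\cap C|}},
\]
and keep $\tau\cap C$ otherwise.
\STATE Return the matching formed by the kept edges.
\end{algorithmic}
\end{algorithm}

Let $U=\sigma+\tau$ be the union of the two matchings, counted with multiplicity. Under $\mu_{\kappa\lambda}\times\mu_\lambda$, the probability of $(\sigma,\tau)$ is $\kappa^{|\sigma|}$ times a function of $U$. So Algorithm~\ref{alg:cross} draws the first matching from its conditional distribution given $U$. It evaluates no likelihoods, and it can change a cycle of any length.

Switching along alternating paths is classical \cite{HL,JS}, and Rabinovich, Sinclair and Wigderson \cite{RSW} used it to define a population dynamics on matchings. Exchanges between neighbouring distributions are familiar from parallel tempering \cite{Geyer}. Entropy decay under recombination on product spaces was studied by Caputo and Sinclair \cite{CS}. What we need is the following inequality, which is uniform in the size and the weights of the graph. All remaining proofs are in Appendix~\ref{app:proofs}.

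\begin{theorem}\label{thm:contraction}
Let $A$ be any nonnegative matrix and let $\lambda>0$. If the pair of matchings $(\sigma,\tau)$ has any joint distribution $P_{\rm in}$, then the distribution $P_{\rm out}$ of $\Cross(\sigma,\tau)$ satisfies
\[
\kl(P_{\rm out},\mu_{\kappa\lambda})\le\tfrac23\,\kl(P_{\rm in},\mu_{\kappa\lambda}\times\mu_\lambda).
\]
\end{theorem}

In particular, crossing a matching with an independent exact draw from $\mu_\lambda$ removes at least a third of its divergence from $\mu_{\kappa\lambda}$. No warm start is required.

\subsection{A ladder of activities}

Set $\lambda_\ell=\kappa^\ell/n$ for $\ell\ge0$. To sample at $\lambda_0$, make the following \emph{proposal}. Independently, each column $j$ selects row $i$ with probability $\lambda_0A_{ij}/(1+\lambda_0)$, and selects no row with probability $1/(1+\lambda_0)$. The probability that two columns select the same row is at most $\binom n2\lambda_0^2\le1/2$. Conditional on there being no such collision, the result has distribution $\mu_{\lambda_0}$.

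\begin{algorithm}[ht]
\caption{Crossover sampler for the CPT}\label{alg:main}
\begin{algorithmic}
\STATE \textbf{Input:} the matrix $A$ of \eqref{eq:A}, and positive integers $L,S,B$.
\STATE Define the random matching $\Draw(\ell,s)$ recursively:
\STATE \quad If $\ell=0$, make $B$ independent proposals and return the first without a collision. If there is none, return the empty matching.
\STATE \quad If $\ell\ge1$ and $s=0$, return the empty matching.
\STATE \quad Otherwise, independently and in parallel, compute $\sigma=\Draw(\ell,s-1)$ and $\tau=\Draw(\ell-1,s-1)$, and return $\Cross(\sigma,\tau)$.
\STATE \textbf{Output:} $\hat\pi=\Draw(L,S)$ if this matching has size $n$, and the identity permutation otherwise.
\end{algorithmic}
\end{algorithm}

If a denominator in \eqref{eq:A} vanishes, we also output the identity. Thus the output is always the identity on inadmissible data.

\section{Running time, validity and power}\label{sec:main}

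Given $\delta\in(0,1/2]$, we choose the parameters as the smallest positive integers satisfying, in turn,
\begin{equation}\label{eq:params}
\lambda_L\ge\frac{4\Gamma n^2}{\delta},\qquad
n\log(1+\lambda_L)\,4^L\Big(\frac56\Big)^S\le\frac{\delta^2}{8},\qquad
2^{S-B}\le\frac\delta4 .
\end{equation}
All three are $O(\log(n\Gamma/\delta))$, and they depend only on $n$, $\Gamma$ and $\delta$. The next theorem is our main result.

\begin{theorem}\label{thm:main}
For every model and every $\Z$, Algorithm~\ref{alg:main} with the parameters \eqref{eq:params} has the following properties.
\begin{enumerate}
\item[(a)] It uses $n^2$ evaluations of $\tilde q$ and runs in parallel time $O(\log n\cdot\log(n\Gamma/\delta))$ on $(n\Gamma/\delta)^{O(1)}$ processors. The implied constants are absolute.
\item[(b)] For every admissible data set, the distribution $\hat P$ of its output satisfies
\[
\tv\big(\hat P,\ (1-f)\cpt+fP_{\rm id}\big)\le\delta/2,
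\]
where $P_{\rm id}$ is the point mass at the identity and $f=\mu_{\lambda_L}(|\sigma|<n)$.
\item[(c)] If the model holds, then $\E[f\mid\Z]\le\delta/2$, and hence
\[
\E\big[\tv(\hat P,\cpt)\mid\Z\big]\le\delta .
\]
\end{enumerate}
\end{theorem}

With a normalized density and $\delta=n^{-c}$, the time is $O(\log^2n)$. The same is true if the normalizing constants are known only up to a polynomial factor.

Part (b) does not use the model. It says that, on unfavourable data, the sampler fails by returning the observed vector, which can only increase a p-value. This gives the following guarantee for the test.

\begin{theorem}\label{thm:test}
Fix any statistic $T$. Let $\hat p$ be the p-value \eqref{eq:pval} computed from $M$ independent runs of Algorithm~\ref{alg:main}. Then $\hat p$ can be coupled with the ideal p-value $p$ so that
\begin{align*}
\PP\{\hat p<p\mid\X,\Y,\Z\}&\le M\delta/2&&\text{for every data set,}\\
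\PP\{\hat p\ne p\mid\Z\}&\le M\delta&&\text{if the model holds.}
\end{align*}
In particular, under the hypotheses of \eqref{eq:bwbs},
\[
\PP\{\hat p\le\alpha\mid\Y,\Z\}\le\alpha+\tv\big(Q_\star^n(\cdot|\Z),Q^n(\cdot|\Z)\big)+M\delta/2 .
\]
If the model holds, then the powers of the two tests differ by at most $M\delta$, at every level and for every distribution of $\Y$ given $(\X,\Z)$.
\end{theorem}

Thus $\hat p+M\delta/2$ is a valid p-value whenever $p$ is. This remains true if the base measure is misspecified or the supplied value of $\Gamma$ is too small, since the first inequality holds for every data set. In Example~\ref{ex:girth}, taking $M$ fixed and $\delta\to0$, we obtain $\hat p=1/(M+1)$ with probability tending to one.

\section{Discussion}

We have shown that the resampling step of the CPT is never inherently sequential when its model is correct. This holds however sharply $X$ depends on $Z$. Theorem~\ref{thm:main} does not involve $\Y$, and the only use of the observed ordering is in the fallback output. The result therefore also applies to posterior sampling for any broken sample with a known conditional density.

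The main practical question is the amount of work. Our recursion can perform up to $2^S$ crossovers, and we have not tried to optimize $\kappa$. It would be valuable to keep polylogarithmic time while reducing the total work to nearly $n^2$, the cost of forming the likelihood matrix. The sequential sampler of \cite{CGVY} has nearly this cost once suitable weights are known, and Theorem~\ref{thm:ratio} suggests that the CPT need not learn them.

A second question is whether the dependence on $\Gamma$ can be removed, which would matter for semiparametric models in which the normalizing constants are entirely unknown. Finally, our use of the model is essential to the proof. Sampling in polylogarithmic parallel time from the permanent of an arbitrary nonnegative matrix remains open.

\appendix

\section{Proofs}\label{app:proofs}

\subsection{Stability of the chain rule under reweighting}

The chain rule splits a Kullback--Leibler divergence among the steps of a sequential experiment. We first show that this split changes little when both distributions are multiplied by the same function close to one. The error must not grow with the number of steps.

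Let $R\ll P$ be probability distributions on the leaves of a finite rooted tree. Each defines a random path from the root. At a node reached with positive probability under $R$, let $r$ and $p$ be the distributions of the next node under $R$ and $P$. Let $k_t=\kl(r,p)$, evaluated at the node from which step $t$ is taken. The chain rule gives
\[
K:=\kl(R,P)=\E_R\sum_tk_t .
\]
Suppose that some of the internal nodes are marked, and define
\[
D(R,P)=\E_R\sum_{t:\ \text{step $t$ leaves a marked node}}k_t\ \in[0,K].
\]

\begin{lemma}\label{lem:stable}
Let $\rho$ be a function on the leaves with $|\rho-1|\le\eps:=1/400$. If $R^*=\rho R$ and $P^*=\rho P$ are both probability distributions, then
\[
D(R^*,P^*)\ge D(R,P)-K/3 .
\]
\end{lemma}

\begin{proof}
Discard the nodes of $P$-probability zero, and add deterministic steps so that all leaves have the same depth. Let $\mathcal F_t$ be generated by the first $t$ steps. In this proof $\E$ denotes expectation under $R$, and $\E_{t-1}=\E[\,\cdot\mid\mathcal F_{t-1}]$. Define
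\[
a_t=\E_P[\rho\mid\mathcal F_t],\qquad b_t=\E_R[\rho\mid\mathcal F_t],\qquad y_t=b_t-a_t,
\]
with $b_t=a_t$ at nodes of $R$-probability zero. Both $a_t$ and $b_t$ lie in $[1-\eps,1+\eps]$. The process $y$ vanishes at the root, where $a_0=b_0=1$, and also at the leaves. Write $\Delta y_t=y_t-y_{t-1}$, and similarly for other processes.

For numbers $r\ge0$ and $p>0$, let $d(r,p)=r\log(r/p)-r+p$. Then $k_t=\sum_xd(r(x),p(x))$, where $x$ ranges over the children of the current node. The inequality $\log v\le v-1$, applied with $v=\sqrt{p/r}$, gives $d(r,p)\ge(\sqrt p-\sqrt r)^2$. Hence
\begin{equation}\label{eq:hell}
|p-r|\le d(r,p)+2\sqrt{r\,d(r,p)} .
\end{equation}

\emph{Step 1: two quadratic variations.} Let
\[
V=\E\sum_t(\Delta y_t)^2,\qquad W=\E\sum_ty_{t-1}^2(\Delta b_t)^2 .
\]
We claim that
\begin{equation}\label{eq:VW}
V+W\le1000\,\eps^2K .
\end{equation}
Put $\beta_t=\E_{t-1}\Delta y_t$ and $G=\E\sum_t|y_{t-1}\beta_t|$. Since $y$ vanishes at both ends, summing the increments of $y^2$ gives
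\[
V=-2\,\E\sum_ty_{t-1}\beta_t\le2G .
\]
Next let $u_t=b_t-1$ and $z_t=y_tu_t$, so that $\Delta z_t=y_{t-1}\Delta b_t+u_t\Delta y_t$. As $b$ is a martingale under $R$,
\[
\E_{t-1}\Delta z_t=u_{t-1}\beta_t+\E_{t-1}[\Delta b_t\Delta y_t].
\]
The process $z$ also vanishes at both ends. Using $|u_t|\le\eps$ and the Cauchy--Schwarz inequality,
\[
\E\sum_t(\Delta z_t)^2=-2\,\E\sum_ty_{t-1}u_{t-1}\Delta z_t\le2\eps^2G+2\eps\sqrt{VW}.
\]
Since $y_{t-1}\Delta b_t=\Delta z_t-u_t\Delta y_t$, it follows that
\[
W\le4\eps^2G+4\eps\sqrt{VW}+2\eps^2V\le4\eps^2G+W/2+10\eps^2V .
\]
Therefore $W\le48\eps^2G$.

It remains to bound $G$. Because $b$ is a martingale under $R$ and $a$ is a martingale under $P$,
\[
\beta_t=-\sum_xr(x)\Delta a_t(x)=\sum_x\big(p(x)-r(x)\big)\Delta a_t(x).
\]
By \eqref{eq:hell} and $|\Delta a_t|\le2\eps$,
\[
|\beta_t|\le2\eps k_t+2\sqrt{k_t\,\E_{t-1}(\Delta a_t)^2}.
\]
Also $|y_{t-1}|\le2\eps$ and $\Delta a_t=\Delta b_t-\Delta y_t$, so
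\[
\E\sum_ty_{t-1}^2(\Delta a_t)^2\le2W+8\eps^2V\le112\eps^2G .
\]
Another application of the Cauchy--Schwarz inequality gives
\[
G\le4\eps^2K+2\sqrt{112\eps^2KG}\le228\eps^2K+G/2 .
\]
Thus $G\le456\eps^2K$. Since $V+W\le(2+48\eps^2)G$, this proves \eqref{eq:VW}.

\emph{Step 2: comparing individual steps.} The transition probabilities under $R^*$ and $P^*$ are $r^*=rb_t/b_{t-1}$ and $p^*=pa_t/a_{t-1}$. Define
\[
w_t=1-\frac{a_tb_{t-1}}{a_{t-1}b_t}=\frac{b_{t-1}\Delta y_t-y_{t-1}\Delta b_t}{a_{t-1}b_t}.
\]
The first expression shows that $|w_t|\le5\eps$. The second shows that $\E\sum_tw_t^2\le3(V+W)$. By homogeneity of $d$, at each child we have
\[
d(r^*,p^*)=\frac{b_t}{b_{t-1}}\,d\big(r,p(1-w_t)\big).
\]
Using $-\log(1-w)\ge w$ and then \eqref{eq:hell},
\begin{align*}
d\big(r,p(1-w_t)\big)&=d(r,p)-r\log(1-w_t)-pw_t\\
&\ge d(r,p)-|p-r|\,|w_t|\\
&\ge\big(\tfrac9{10}-5\eps\big)d(r,p)-10\,rw_t^2 .
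\end{align*}
The probability of reaching a node at depth $t-1$ under $R^*$ is $b_{t-1}$ times its probability under $R$. We now sum over the marked nodes and their children. Since $b_t\ge1-\eps$ and $d\ge0$,
\begin{align*}
D(R^*,P^*)&\ge(1-\eps)\Big[\big(\tfrac9{10}-5\eps\big)D(R,P)-30(V+W)\Big]\\
&\ge D(R,P)-\big(\tfrac1{10}+6\eps+30000\,\eps^2\big)K .
\end{align*}
For $\eps=1/400$, the last coefficient is $0.3025<1/3$.
\end{proof}

\subsection{Proving entropy contraction}

We reveal the two matchings one connected component at a time. The divergence of the first matching is at most the part of the chain rule contributed by questions about it, a quantity similar to directed information \cite{Massey}. An approximate symmetry then shows that this part is at most two thirds of the total.

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
Let $P=\mu_{\kappa\lambda}\times\mu_\lambda$. Let $R$ be the joint distribution of the output of the crossover and its complement in the union $U$ of the inputs. From now on, $(\sigma,\tau)$ denotes a pair drawn from $R$ or from $P$.

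The crossover preserves $U$ and redraws the pair from its conditional distribution under $P$. Hence $\mathrm dR/\mathrm dP=g(U)$ for some function $g$, and $\kl(R,P)\le\kl(P_{\rm in},P)$ by data processing. The first marginal of $R$ is $P_{\rm out}$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\kl(P_{\rm out},\mu_{\kappa\lambda})\le\tfrac23\,\kl(R,P).
\end{equation}

\emph{Step 1: the exploration.} Order the $2n$ vertices. A $\sigma$-query at a vertex returns its partner in $\sigma$, or reports that it has none. We then say that the vertex, and its partner if there is one, are known in $\sigma$. Define $\tau$-queries in the same way.

The exploration proceeds in phases. A phase starts at the first vertex $v$ that is known in neither matching. It makes a $\sigma$-query at $v$ and then a $\tau$-query at $v$. After that, as long as some vertex is known in exactly one matching, it queries the first such vertex in the other matching. The phase thus reveals exactly the component of $v$ in $\sigma\cup\tau$, with each edge labelled by the matchings that contain it. When all phases are complete, both matchings are known.

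The possible histories form a tree. Mark the nodes at which a $\sigma$-query is made. Each history is an event of the form $\{\sigma\in E_1\}\cap\{\tau\in E_2\}$, where $E_1$ and $E_2$ record the answers to the two types of query. Under $P$, given a history, the two matchings are therefore independent, and $\sigma$ has distribution $\mu_{\kappa\lambda}(\cdot\mid E_1)$.

\emph{Step 2: bounding the marginal divergence.} Suppose that step $t$ is a $\sigma$-query, and let $\xi_t$ be its answer. Let $r_t$ and $p_t$ be the conditional distributions of $\xi_t$ given the history, under $R$ and $P$. Let $\tilde r_t$ be the distribution of the answer to the same query under $P_{\rm out}(\cdot\mid E_1)$.

The events $E_1$ decrease from the whole space to $\{\sigma\}$, and they change only at $\sigma$-queries. Telescoping gives
\[
P_{\rm out}(\sigma)=\prod_{\sigma\text{-queries }t}\tilde r_t(\xi_t),\qquad
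\mu_{\kappa\lambda}(\sigma)=\prod_{\sigma\text{-queries }t}p_t(\xi_t).
\]
The probability vector $\tilde r_t$ is determined by the history. By Gibbs' inequality, the conditional mean of $\log\tilde r_t(\xi_t)$ under $R$ is at most that of $\log r_t(\xi_t)$. Hence
\begin{equation}\label{eq:directed}
\kl(P_{\rm out},\mu_{\kappa\lambda})
=\E_R\sum_{\sigma\text{-queries }t}\log\frac{\tilde r_t(\xi_t)}{p_t(\xi_t)}\le D(R,P).
\end{equation}

\emph{Step 3: symmetry within a phase.} Fix a history of positive $R$-probability at which a phase starts, at the vertex $v$. Let $\omega$ be the labelled component $C$ that the phase reveals. Let $\bar R$ and $\bar P$ be its conditional distributions under $R$ and $P$, regarded as distributions on the leaves of the tree for this phase. Write $\omega^*$ for $\omega$ with the labels $\sigma$ and $\tau$ exchanged.

The outcomes $\omega$ and $\omega^*$ use the same edges and leave the same vertices unexplored. Therefore
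\[
\bar P(\omega^*)=\rho(\omega)\bar P(\omega),\qquad
\rho(\omega)=\kappa^{|\tau\cap C|-|\sigma\cap C|}\in\{\kappa^{-1},1,\kappa\}.
\]
Moreover, $\bar R(\omega)/\bar P(\omega)$ is proportional to the conditional mean of $g(U)$ under $P$, given the history and $\omega$. This mean is unchanged when $\omega$ is replaced by $\omega^*$. Indeed, the revealed part of $U$ is the same, and the distribution of the remaining part depends only on the set of unexplored vertices. It follows that the probability distributions $R^*(\omega)=\bar R(\omega^*)$ and $P^*(\omega)=\bar P(\omega^*)$ satisfy $R^*=\rho\bar R$ and $P^*=\rho\bar P$. Writing $K=\kl(\bar R,\bar P)$, Lemma~\ref{lem:stable} gives
\begin{equation}\label{eq:lower}
D(R^*,P^*)\ge D(\bar R,\bar P)-K/3 .
\end{equation}

We next bound $D(R^*,P^*)$ from above. Exchanging the labels exchanges the first two answers of the phase. Each later query keeps its vertex and its answer, and changes its type. So, from the third query onwards, the contribution of the $\sigma$-queries for $(R^*,P^*)$ equals the contribution of the $\tau$-queries for $(\bar R,\bar P)$.

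The first query contributes to $D(R^*,P^*)$ the divergence between the marginal distributions, under $\bar R$ and $\bar P$, of the answer to the $\tau$-query at $v$. Under $\bar P$ this answer is independent of the first answer. By convexity of the divergence in its first argument, this contribution is at most that of the second query to the chain rule for $(\bar R,\bar P)$. The second query is a $\tau$-query, so it does not enter $D(R^*,P^*)$. Altogether, $D(R^*,P^*)$ is at most the total contribution of the $\tau$-queries for $(\bar R,\bar P)$:
\begin{equation}\label{eq:upper}
D(R^*,P^*)\le K-D(\bar R,\bar P).
\end{equation}

Combining \eqref{eq:lower} and \eqref{eq:upper} gives $D(\bar R,\bar P)\le\frac23K$. We sum this over all histories at which a phase starts, weighted by their probabilities under $R$. By the chain rule, the result is $D(R,P)\le\frac23\kl(R,P)$. Together with \eqref{eq:directed}, this proves \eqref{eq:goal}.
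\end{proof}

\subsection{Proving the guarantees for the sampler and the test}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) The recursion is a binary tree of height at most $S$, which we evaluate one layer at a time from the leaves. The matrix $A$ and its cumulative column sums are computed in parallel time $O(\log n)$. Each proposal is generated by binary search, and checked for collisions, in time $O(\log n)$. Selecting the first successful proposal takes time $O(\log B)$.

In a crossover, $\sigma\triangle\tau$ has maximum degree two. Pointer jumping identifies its components and counts their edges of each type in time $O(\log n)$. One random choice is then made for each component. The total time is $O(S\log n)$, and the number of processors is polynomial in $n$, $B$ and $2^S$. Since $S$ and $B$ are $O(\log(n\Gamma/\delta))$, the claim follows.

(b) Consider first the idealized recursion in which every call with $\ell=0$ returns an exact draw from $\mu_{\lambda_0}$. There are at most $2^S$ such calls. In the actual algorithm, each finds no valid proposal with probability at most $2^{-B}$, and otherwise it is exact. So the two recursions can be coupled to agree with probability at least $1-\delta/4$.

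In the idealized recursion, let $e(\ell,s)$ be the divergence of the distribution of $\Draw(\ell,s)$ from $\mu_{\lambda_\ell}$. Then $e(0,s)=0$. Since the columns of $A$ sum to one, for $1\le\ell\le L$,
\[
e(\ell,0)=\log\sum_k\lambda_\ell^km_k\le n\log(1+\lambda_L)=:K_0 .
\]
The two inputs to each crossover are independent, so their divergences add. Theorem~\ref{thm:contraction} gives, for $\ell,s\ge1$,
\[
e(\ell,s)\le\tfrac23\big[e(\ell,s-1)+e(\ell-1,s-1)\big].
\]
As $\frac23(1+\frac14)=\frac56$, induction on $s$ yields $e(\ell,s)\le K_04^\ell(5/6)^s$. By \eqref{eq:params}, $e(L,S)\le\delta^2/8$. By Pinsker's inequality, the idealized draw is within $\delta/4$ of $\mu_{\lambda_L}$ in total variation. The actual draw is therefore within $\delta/2$.

The output step replaces every matching of size less than $n$ by the identity. It maps $\mu_{\lambda_L}$ to $(1-f)\cpt+fP_{\rm id}$, and it cannot increase total variation distance.

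(c) By Theorem~\ref{thm:ratio} and \eqref{eq:params}, $\E[f\mid\Z]\le2\Gamma n^2/\lambda_L\le\delta/2$. By (b), $\tv(\hat P,\cpt)\le\delta/2+f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
On inadmissible data, $\hat p=p=1$. Fix an admissible data set and draw the $M$ ideal permutations. Independently replace each of them by the identity with probability $f$, and let $p'$ be the resulting p-value.

The identity is always counted in the numerator of \eqref{eq:pval}, so $p'\ge p$. Also $p'=p$ with probability at least $1-Mf$. By Theorem~\ref{thm:main}(b), the modified permutations can be coupled with $M$ independent outputs of the sampler so that all of them agree with probability at least $1-M\delta/2$. Given the data, we therefore have
\[
\PP\{\hat p<p\mid\X,\Y,\Z\}\le M\delta/2,\qquad
\PP\{\hat p\ne p\mid\X,\Y,\Z\}\le M\delta/2+Mf .
\]
The first inequality, together with \eqref{eq:bwbs}, gives the bound on the Type~I error. The quantity $f$ depends only on $(\X,\Z)$. So, under the model, averaging the second inequality and applying Theorem~\ref{thm:main}(c) gives $\PP\{\hat p\ne p\mid\Z\}\le M\delta$, whatever the distribution of $\Y$. The statement about power follows.
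\end{proof}

\end{document}
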